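\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Os}{O^{*}}
\newcommand{\vol}{\operatorname{vol}}

\title{Odd cycles and the hypercube coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bondy and Erd\H os conjectured that the $q$-color Ramsey number of an odd cycle $C_\ell$ with $\ell>3$ is $2^{q-1}(\ell-1)+1$. Day and Johnson showed that this fails when $q$ is large in terms of $\ell$. Jenssen and Skokan proved it when $\ell$ is large in terms of $q$, by a compactness argument which gives no bound on how large $\ell$ must be.

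We prove the conjecture for all odd $\ell\ge 2^{Cq}$, where $C$ is an absolute constant. In the same range we solve the corresponding counting problem: the $q$-color Ramsey multiplicity constant of $C_\ell$ is exactly $2^{-(q-1)(\ell-1)}$.
\end{abstract}

\section{Introduction}
\subsection{Background}
The \emph{Ramsey number} $r_q(H)$ of a graph $H$ is the least $N$ such that every $q$-coloring of $E(K_N)$ has a monochromatic copy of $H$. For larger $N$, one can ask for the minimum number of monochromatic labeled copies of $H$. After division by $N^{v(H)}$, this minimum tends to a limit $c_q(H)$, the \emph{Ramsey multiplicity constant}. For odd cycles, a single construction bounds both quantities.

\begin{Def}
A \emph{tiling} is a partition of $\{0,1\}^q$ into subcubes of dimension one or two. We write $I(T)$ for the set of free coordinates of a tile $T$. In a \emph{hypercube coloring}, the vertices are split into sets $V_T$ with sizes proportional to $|I(T)|$. Edges inside $V_T$ get colors from $I(T)$. An edge between $V_T$ and $V_{T'}$ gets a color $i$ such that coordinate $i$ is fixed in both tiles and takes different values on them.
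\end{Def}

A tile has $2|I(T)|$ points, so $\sum_T|I(T)|=2^{q-1}$. The edges of any one color which run between different sets form a bipartite graph, and this graph avoids the sets in which that color is used internally. Hence every monochromatic odd cycle lies inside one set $V_T$. Using $2^{q-1}$ one-dimensional tiles, we find that for odd $\ell$,
\begin{equation}\label{eq:construction}
r_q(C_\ell)\ge 2^{q-1}(\ell-1)+1\qquad\text{and}\qquad c_q(C_\ell)\le 2^{-(q-1)(\ell-1)}.
\end{equation}
Two-dimensional tiles give the same bound on $c_q(C_\ell)$ if their edges are colored at random.

The conjecture of Bondy and Erd\H os \cite{BE} asserts that the first bound is tight for odd $\ell>3$. For $q=2$ this is a theorem of Rosta \cite{Ro} and of Faudree and Schelp \cite{FS}. For $q=3$ it was proved asymptotically by \L uczak \cite{Lu}, and for large $\ell$ by Kohayakawa, Simonovits, and Skokan \cite{KSS}. For general $q$, \L uczak, Simonovits, and Skokan \cite{LSS} came within a factor of order $q$. Jenssen and Skokan \cite{JS} then proved the conjecture for every $q$ and all sufficiently large odd $\ell$. Some lower bound on $\ell$ is needed, since Day and Johnson \cite{DJ} disproved the conjecture for every fixed $\ell$ and large $q$. The proof in \cite{JS} combines the regularity lemma with compactness, and leaves open the problem of finding any effective bound on $\ell$ in terms of $q$.

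The second bound in \eqref{eq:construction} is due to Jagger, \v S\v tov\'\i\v cek, and Thomason \cite{JST}. Sidorenko \cite{Si} proved that it is tight for $q=2$. It is not tight for triangles, where $c_3(C_3)=1/25$ by a theorem of Cummings et al.\ \cite{CKPSTY}, and $c_4(C_3)=1/256$ by a theorem of Kiem, Pokutta, and Spiegel \cite{KPS}. As far as we know, these are the only values of $c_q(C_\ell)$ which have been determined with $q\ge3$ and $\ell$ odd.

\subsection{Our results}
Our first theorem makes the Jenssen--Skokan theorem effective, with a single-exponential bound.

\begin{thm}\label{thm:ramsey}
There is an absolute constant $C$ such that for all $q\ge2$ and all odd $\ell\ge2^{Cq}$,
\[
r_q(C_\ell)=2^{q-1}(\ell-1)+1.
\]
\end{thm}

Our second theorem shows that hypercube colorings also minimize the density of long odd cycles.

\begin{thm}\label{thm:mult}
There is an absolute constant $C$ such that for all $q\ge2$ and all odd $\ell\ge2^{Cq}$,
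\[
c_q(C_\ell)=2^{-(q-1)(\ell-1)}.
\]
Moreover, every asymptotically optimal $q$-coloring of $E(K_N)$ admits a tiling and a vertex partition into sets $V_T$ of size $(2^{1-q}|I(T)|+o(1))N$, such that all but $o(N^2)$ of the edges inside each $V_T$ have colors in $I(T)$.
\end{thm}

We do not determine the true threshold for $\ell$. However, replacing $2^{Cq}$ by $2^{o(q)}$ in either theorem would improve the best bound we know for a problem of Erd\H os and Graham; see Section~\ref{sec:threshold}.

\subsection{The method}
Our starting point is an idea of Fox and Wigderson \cite{FW}. They determined the Ramsey multiplicity of graphs obtained from a color-critical graph by adding many pendant edges. The pendant edges make the number of copies exponentially sensitive to degrees, so a color whose degrees exceed the extremal value even slightly must almost avoid the critical graph. They sort the vertices by the set of colors in which their degree is high, deduce a rough structure, and use the critical edge to make it exact. They note that the sorting step breaks down for chromatic number three, and also for four or more colors.

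An odd cycle is a critical edge together with a long path, and we let the path play the role of the pendant edges. Thus each color must be almost bipartite wherever its density exceeds $2^{1-q}$ by a small factor. We again sort the vertices by the colors in which this happens. To control all $q$ colors at once, we use one weighted inequality, which shows that almost every vertex has low density in exactly one or two colors. We then assign \emph{every} vertex to a tile, which reduces both theorems to known results on two colors.

Labeling vertices by subcubes goes back to \cite{LSS,JS}, and Jenssen and Skokan found the link between extremal colorings and perfect matchings of the cube. Our inequality replaces their nonlinear optimization. It comes from a product of positive semidefinite kernels, in the spirit of Janzer and Yip's use of the Lov\'asz theta function \cite{JY}. In place of a regular partition we use two standard tools: splitting along sparse cuts (compare \cite{KLOS}) and a reservoir of connecting paths (compare \cite{RRS}).

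\subsection{Outline and notation}
Section~\ref{sec:lemmas} collects general lemmas. Section~\ref{sec:structure} proves the structural result behind both theorems, and Section~\ref{sec:proofs} deduces them. We end with some remarks in Section~\ref{sec:conclusion}.

All host graphs have vertex set $V$, with $|V|=N$. The \emph{measure} of $S\subseteq V$ is $\mu(S)=|S|/N$. Sets of ordered tuples are measured in the same way, and integrals are averages. An edge counts as two ordered pairs. For a graph $W$, we write $e_W(S,S')$ for the measure of the edges in $S\times S'$, and $e_W(S)=e_W(S,S)$. We call $W$ \emph{$\theta$-sparse} if $e_W(S)\le\theta\mu(S)$ for all $S$.

We identify $W$ with its adjacency matrix, acting on $L^2(\mu)$. Thus $W^j(x,y)$ is the number of walks of length $j$ from $x$ to $y$, divided by $N^{j-1}$. We let $t(W)=\operatorname{tr}W^\ell$ be the measure of the closed walks $(x_1,\dots,x_\ell)$, and use the same notation for weighted graphs. The induced subgraph $W[S]$ is regarded as a graph on $V$. Logarithms are natural.

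\section{General lemmas about long odd cycles}\label{sec:lemmas}
We begin with the known results that we need.

\begin{lem}\label{lem:known}
\hfill
\begin{enumerate}[label=(\alph*)]
\item \textup{(Erd\H os--Gallai \cite{EGa})} A graph of average degree greater than $h-1$ has a path with $h$ edges.
\item \textup{(Bondy \cite{Bo})} An $n$-vertex graph of minimum degree greater than $n/2$ contains $C_\ell$ for all $3\le\ell\le n$.
\item \textup{(Benevides, \L uczak, Scott, Skokan, and White \cite{BLSSW})} There is an absolute constant $n_0$ such that, for $n\ge n_0$, every $2$-edge-colored $n$-vertex graph of minimum degree greater than $3n/4$ has a monochromatic $C_\ell$ for all $4\le\ell\le\lceil n/2\rceil$.
\item \textup{(Sidorenko \cite{Si})} Every symmetric $U$ with values in $[0,1]$ satisfies $t(U)+t(1-U)\ge2^{1-\ell}$.
\end{enumerate}
\end{lem}

For the next three lemmas, fix $\eps,\theta\in(0,1]$ and assume that $N\ge2/\theta$. Set $\delta=\eps\theta/4$, and let $k$ be the least even integer with $k\ge2\delta^{-5}+2$. We first separate the dense parts of a graph from the rest.

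\begin{lem}\label{lem:pieces}
Every graph $W$ has a family of disjoint vertex sets, called \emph{pieces}, with the following properties. Each piece $P$ is split into two \emph{sides} $P^+$ and $P^-$, and $G_P$ denotes the bipartite subgraph of $W$ between them.
\begin{enumerate}[label=(\alph*)]
\item After deleting a set of edges of measure at most $\eps$, each edge lies either inside a piece or in a $\theta$-sparse subgraph $W^0$ which avoids all the pieces.
\item No graph $W[P]$ is $\theta$-sparse.
\item Each $G_P$ has minimum degree at least $\delta N$.
\item Let $i\ge k$, and let $x,y\in P$ be on the same side if $i$ is even and on opposite sides if $i$ is odd. Then the simple random walk on $G_P$ started at $x$ is at $y$ after $i$ steps with probability at least $\delta/N$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the single part $V$. While some part $P$ has a subset $S$ with $e_W(S,P\setminus S)<\eps\mu(S)\mu(P\setminus S)$, split $P$ into $S$ and $P\setminus S$. Each pair of vertices is separated at most once, so the edges between different final parts have measure at most $\eps$. Let the pieces be the final parts which do not induce $\theta$-sparse graphs, and let $W^0$ consist of the edges inside the other parts. This gives (a) and (b). Since $e_W(S)\le\mu(S)^2$, each piece has measure greater than $\theta$.

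Let the sides of a piece $P$ form a maximum cut of $W[P]$, and write $G=G_P$. Switching the side of every vertex in a set $S\subseteq P$ cannot enlarge the cut. Therefore
\begin{equation}\label{eq:cut}
e_G(S,P\setminus S)\ge\tfrac12e_W(S,P\setminus S)\ge\tfrac\eps2\mu(S)\mu(P\setminus S).
\end{equation}
Taking $S$ to be a single vertex gives (c).

For (d), let $d(x)\in[\delta,1]$ be the degree of $x$ in $G$ divided by $N$, and let $\vol(S)=\int_Sd\le\mu(S)$. As $\vol(P)\ge\delta\theta$, inequality \eqref{eq:cut} gives $e_G(S,P\setminus S)\ge\delta^2\vol(S)$ whenever $\vol(S)\le\vol(P)/2$. Cheeger's inequality \cite{SJ} states that a random walk of conductance $\Phi$ has second eigenvalue at most $1-\Phi^2/2$. So the second eigenvalue of $A(x,y)=G(x,y)/\sqrt{d(x)d(y)}$ is at most $1-\delta^4/2$.

As $G$ is bipartite, the spectrum of $A$ is symmetric. The unit eigenfunctions for $1$ and $-1$ are $\sqrt{d/\vol(P)}$ and the same function with its sign changed on $P^-$. Also $\|A(x,\cdot)\|_2^2\le1/\delta$. Expanding $A^i(x,y)=\langle A(x,\cdot),A^{i-2}A(y,\cdot)\rangle$ in eigenfunctions, we get
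\[
A^i(x,y)\ge\frac{2\sqrt{d(x)d(y)}}{\vol(P)}-\frac{(1-\delta^4/2)^{i-2}}{\delta}.
\]
The probability in (d) equals $N^{-1}\sqrt{d(y)/d(x)}\,A^i(x,y)$. It is thus at least $N^{-1}(2\delta-\delta^{-3/2}e^{-1/\delta})\ge\delta/N$.
\end{proof}

We call an edge $yy'$ of $W$ \emph{costly} if there is a side of a piece in which both $y$ and $y'$ have at least $\delta N$ neighbors. By Lemma~\ref{lem:pieces}(c), every edge inside a side is costly. The next two lemmas explain the name. The first shows that one costly edge forces a cycle of the prescribed length.

\begin{lem}\label{lem:cycle}
Let $\ell$ be odd, with $\theta N\ge(1+\eps)(\ell-1)$ and $\ell\ge\delta^{-20}\log N$. If $W$ has a costly edge, then $W$ contains $C_\ell$.
\end{lem}

\begin{proof}
The assumptions give $N\ge\ell$. Let $yy'$ be costly because of a side of $P$, and write $G=G_P$. In that side, pick distinct neighbors $a$ of $y$ and $a'$ of $y'$, outside $\{y,y'\}$. We first reserve some short paths.

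If each vertex of $P$ has at least $\delta N/2$ available neighbors in $G$, then some available vertex is adjacent to a $\delta/2$ fraction of any given subset of $P$. Using this to choose two disjoint dominating sets greedily, we obtain $D\subseteq P\setminus\{y,y',a,a'\}$ with $|D|\le5\delta^{-1}\log N$ in which every vertex of $P$ has two $G$-neighbors.

For each $w\in D$, each $b\in\{a,a'\}$, and each of the three $i\in[k,k+5]$ of the correct parity, we reserve a path of length $i$ in $G$ from $w$ to $b$. We require these paths to be internally disjoint, with interiors avoiding $D\cup\{y,y',a,a'\}$. Let $F$ consist of this last set and all vertices reserved so far. Since $k+5\le4\delta^{-5}$ and $\delta\le1/4$, we always have $|F|\le\delta^{-10}\log N$.

To find the next path, run the random walk on $G$ from $w$. Each step visits any given vertex with probability at most $1/(\delta N)$. So the probability that the walk is at $b$ after $i$ steps, and that one of its interior vertices is repeated or lies in $F$, is at most
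\[
\frac{i(|F|+i)}{(\delta N)^2}\le\frac{8\delta^{-15}\log N}{(\delta N)^2}<\frac\delta N.
\]
By Lemma~\ref{lem:pieces}(d), the required path exists.

Now let $F$ be the final reserved set. By Lemma~\ref{lem:pieces}(b), $W[P]$ has a subgraph of average degree greater than $\theta N$. Removing $F$ leaves a subgraph of average degree at least $\theta N-2|F|\ge\ell-1$. By Lemma~\ref{lem:known}(a), $W[P\setminus F]$ has a path $Q$ of length $h=\ell-2k-7$. Choose distinct $w,w'\in D$ which are $G$-neighbors of the two ends of $Q$.

Suppose that $w$ and $w'$ are on the same side. Then there are reserved paths from $w$ to $a$ and from $w'$ to $a'$, with lengths $(k,k+2)$ or $(k+1,k+1)$. With $Q$ and the path $ayy'a'$, they form a cycle of length $h+2+(2k+2)+3=\ell$.

Otherwise, there are reserved paths from $w$ and from $w'$ to $a$, with lengths $(k,k+5)$ or $(k+1,k+4)$. With $Q$, they form a cycle of length $h+2+(2k+5)=\ell$.
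\end{proof}

The second lemma is the counting version of the first.

\begin{lem}\label{lem:walks}
Let $\ell\ge2k+7$ be odd, and let $yy'$ be costly because of a side of $P$. Then the tuples $(x_3,\dots,x_\ell)\in P^{\ell-2}$ for which $(y,y',x_3,\dots,x_\ell)$ is a closed walk have measure at least $\delta^{2k+7}\theta^\ell$.
\end{lem}

\begin{proof}
Let $A=W[P]$. Its largest eigenvalue $\lambda$ exceeds $\theta$, by Lemma~\ref{lem:pieces}(b). A nonnegative unit eigenfunction $\varphi$ satisfies $\varphi=A\varphi/\lambda\le1/\lambda$, so $\langle1_P,\varphi\rangle\ge\lambda$. The number $h=\ell-2k-5$ is even, so $A^h$ is positive semidefinite and $\langle1_P,A^h1_P\rangle\ge\lambda^{h+2}\ge\theta^\ell$. Hence some side $X$ of $P$ satisfies $\langle1_X,A^h1_X\rangle\ge\theta^\ell/4$.

The random walk on $G_P$ follows any given walk of length $i$ with probability at most $(\delta N)^{-i}$. So $G_P^i(x,z)\ge\delta^{i+1}$ for all $x,z,i$ as in Lemma~\ref{lem:pieces}(d). Let $a,a'$ lie on a common side of $P$. Joining them to $X$ by walks of lengths $(k,k+2)$ or $(k+1,k+1)$ shows that $A^{\ell-3}(a,a')\ge\delta^{2k+4}\theta^\ell/4$. Finally, $x_3$ and $x_\ell$ can each be chosen from a set of measure at least $\delta$ in a common side, and $\delta\le1/4$.
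\end{proof}

Our last lemma shows that Sidorenko's inequality survives the loss of a few edges. We write $W_i$ for the graph of color $i$.

\begin{lem}\label{lem:robust}
Let $\ell\ge7$ be odd, let $S\subseteq V$ have measure $m>0$, and let $I$ be a set of $s\in\{1,2\}$ colors. Let $\beta$ be the measure of the pairs in $S\times S$ which are not edges with a color in $I$. If $\beta\le m^2/1000$, then
\[
\sum_{i\in I}t(W_i[S])\ge s\Big(\frac ms\Big)^\ell e^{-100\ell\beta/m^2}.
\]
\end{lem}

\begin{proof}
Rescale so that $m=1$. Let $U_1,U_2$ be the two colors if $s=2$, and let both equal half of the single color if $s=1$. Put $Z=1-U_1-U_2$, so that $\int Z=\beta$. We must show that $t(U_1)+t(U_2)\ge2^{1-\ell}e^{-100\ell\beta}$.

Let $U$ be symmetric with values in $[0,1]$ and mean $d$. Then $\lambda_{\max}(U)\ge d$, and the squares of its negative eigenvalues sum to at most $d-d^2\le1/4$. Also $\lambda_{\min}(U)\ge-1/2$, since $\langle f,Uf\rangle\ge-2\|f_+\|_1\|f_-\|_1\ge-\|f\|_2^2/2$. Therefore
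\begin{equation}\label{eq:spectral}
t(U)\ge\lambda_{\max}(U)^\ell-\tfrac14|\lambda_{\min}(U)|^{\ell-2}\ge\lambda_{\max}(U)^\ell-2^{-\ell},
\end{equation}
where we read $\lambda_{\min}$ as $0$ if there is no negative eigenvalue.

First suppose that $\ell\beta\le1/24$. Let $U=U_1+Z$ and $R=\lambda_{\max}(U)$, and let $\tau=t(U)+t(U_2)$. Lemma~\ref{lem:known}(d) gives $\tau\ge2^{1-\ell}$, so $R^\ell\le3\tau/2$ by \eqref{eq:spectral}. Whether or not $R\ge1/2$, it follows that $R^{\ell-3}\le12\tau$. As $U^{\ell-1}(x,y)\le R^{\ell-3}$ for all $x,y$, we have
\[
t(U)-t(U_1)\le\ell\int Z(x,y)U^{\ell-1}(x,y)\le12\ell\beta\tau.
\]
Hence $t(U_1)+t(U_2)\ge(1-12\ell\beta)\tau\ge2^{1-\ell}e^{-24\ell\beta}$.

Now suppose that $\ell\beta>1/24$. Let $F=(U_1-U_2)/2$, so that $U_1=(1-Z)/2+F$. The operator norm of $Z$ is at most $\sqrt\beta$. So if $\lambda_{\min}(U_1)<-0.4$, then $F$ has an eigenvalue below $-0.38$. Likewise, if $\lambda_{\min}(U_2)<-0.4$, then $F$ has an eigenvalue above $0.38$. These cannot both happen, as $\int F^2\le1/4$. We may thus assume that $\lambda_{\min}(U_2)\ge-0.4$.

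If $U_2$ has mean at least $1/2-2\beta$, then \eqref{eq:spectral} gives
\[
t(U_2)\ge2^{-\ell}\big((1-4\beta)^\ell-0.8^{\ell-2}\big)\ge2^{-\ell-1}e^{-8\ell\beta}.
\]
Otherwise $U_1$ has mean at least $1/2+\beta$, and $t(U_1)\ge2^{-\ell}((1+2\beta)^\ell-1)\ge2^{-\ell}/12$. In both cases $t(U_1)+t(U_2)\ge2^{1-\ell}e^{-8\ell\beta}/24$. This suffices, since $1/24\ge e^{-80\ell\beta}$.
\end{proof}

\section{Colorings with few costly edges}\label{sec:structure}
\subsection{Choices of parameters}
From now on, $\Os(X)$ denotes a quantity of absolute value at most $2^{C_0q}X$, for some absolute constant $C_0$. These implied constants never depend on $\eps$, $\ell$, or $N$. We set
\[
\rho=2^{1-q},\qquad\eps=2^{-C_1q},\qquad\theta=(1+\eps)\rho,
\]
where the absolute constant $C_1$ is large compared with all the implied constants. We define $\delta$ and $k$ as in Section~\ref{sec:lemmas}, and put
\[
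\Lambda=\delta^{2k+7}\theta^\ell/\rho^{\ell-1}=\delta^{2k+7}\rho(1+\eps)^\ell.
\]
Both $1/\delta$ and $k$ are $2^{O(q)}$. So if $C$ is large in terms of $C_1$ and $n_0$, then every $\ell\ge2^{Cq}$ satisfies
\begin{equation}\label{eq:params}
\ell\ge\max\{n_0,\ 2k+7,\ \delta^{-20}\log(2^q\ell)\}\qquad\text{and}\qquad\Lambda\ge\frac{2\ell}{\eps\delta}.
\end{equation}

\subsection{The structure theorem}
Fix a $q$-coloring $W_1,\dots,W_q$ of $E(K_N)$ with $N\ge1/\eps$, and apply Lemma~\ref{lem:pieces} to each color. We regard pieces of different colors as distinct objects. An edge is costly if it is costly in its own color. Let $\pi$ be the total measure of the costly edges.

The next proposition says that if $\pi$ is small, then all the vertices can be distributed among the tiles of a tiling. We allow a vertex to be placed in several tiles, and such vertices account for every non-costly edge of a wrong color.

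\begin{prop}\label{prop:structure}
Suppose that $\pi\le\eps\delta$. Then there are disjoint vertex sets $B$, called \emph{blocks}, each with a set $I(B)$ of $s_B\in\{1,2\}$ colors and a set $S_B\supseteq B$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item The blocks correspond to the tiles of a tiling, with $I(B)$ being the set of free coordinates. In particular, $\sum_Bs_B=2^{q-1}$.
\item Each block $B$ has measure at least $\rho/2$, and meets no piece whose color is in $I(B)$.
\item The sets $S_B$ cover $V$, and $Y=\bigcup_B(S_B\setminus B)$ has measure $\Os(\eps)$.
\item Let $M\subseteq Y$ be the set of vertices lying in at least two sets $S_B$. In each $S_B$, the non-costly edges with colors outside $I(B)$ form a graph of maximum degree $\Os(\eps)N$, all of whose edges meet $M$.
\end{enumerate}
\end{prop}

\begin{proof}
The \emph{type} of a vertex $x$ is the list of all sides which contain it. Let $I(x)$ be the set of colors in which $x$ lies in no piece, and let $s(x)=|I(x)|$ and $u(x)=2^{q-s(x)}$. Two vertices are \emph{nested} if the list of one is contained in the list of the other. For a piece $P$, let $\chi_P=1_{P^+}-1_{P^-}$, and define
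\[
K(x,y)=\prod_{i=1}^q\Big(1+\sum_{P\text{ of color }i}\chi_P(x)\chi_P(y)\Big).
\]
After expanding the product, every term integrates to a square, and one term is the constant $1$. Thus
\begin{equation}\label{eq:psd}
\int K\ge1.
\end{equation}
If some piece has $x$ and $y$ on opposite sides, then $K(x,y)=0$. Otherwise $K(x,y)=2^j$, where $j$ is the number of pieces containing both. Consequently $K(x,y)=\min\{u(x),u(y)\}$ for nested pairs, and $K(x,y)\le\min\{u(x),u(y)\}-1$ for all other pairs.

Call a pair \emph{stray} if it is diagonal, costly, or deleted in Lemma~\ref{lem:pieces}(a). The stray pairs have measure $\Os(\eps)$. If a non-stray edge lies in a piece of its own color, then it joins the two sides. Hence
\begin{equation}\label{eq:low}
\text{every non-stray pair with $K(x,y)\ne0$ is an edge of $W_i^0$ for some $i\in I(x)\cap I(y)$.}
\end{equation}
Our first claim compares \eqref{eq:psd} with the sparseness of the graphs $W_i^0$. We abbreviate $e_{W_i^0}$ to $e_i$, and let $A_i=\{x:I(x)=\{i\}\}$.

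\begin{claim}\label{cl:weights}
The vertices with $s(x)\notin\{1,2\}$ have measure $\Os(\eps)$, and so do the non-nested edges of the graphs $W_i^0$. Moreover, $\sum_ie_i(A_i)\ge\rho\sum_i\mu(A_i)-\Os(\eps)$.
\end{claim}

\begin{proof}
Let $\nu$ be the measure of the non-nested edges of the graphs $W_i^0$, and let $L_i(z)$ be the set of $x$ with $i\in I(x)$ and $u(x)>z$. By \eqref{eq:psd} and \eqref{eq:low},
\[
1+\nu-\Os(\eps)\le\sum_i\int W_i^0(x,y)\min\{u(x),u(y)\}=\sum_i\int_0^\infty e_i(L_i(z))\,dz.
\]
We have $e_i(L_i(z))\le\theta\mu(L_i(z))$ for every $z$, and $L_i(z)=A_i$ for $2^{q-2}\le z<2^{q-1}$. So the right-hand side is at most
\[
\theta\int s(x)u(x)-2^{q-2}\sum_i\big(\theta\mu(A_i)-e_i(A_i)\big),
\]
and each term of the last sum is nonnegative. Finally, $\theta s(x)u(x)=(1+\eps)s(x)2^{1-s(x)}$. The function $s2^{1-s}$ equals $1$ for $s\in\{1,2\}$, and is at most $3/4$ for every other integer $s\ge0$. All three assertions follow.
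\end{proof}

We identify a type with its set of vertices. For a type $X$ with $s(X)\in\{1,2\}$, put $r_X=\mu(X)/(s(X)\rho)$. Sums over $X$ below range over these types. We define the blocks to be the types with $r_X\ge1/2$, and write $s_B=s(B)$. Then (b) holds, and there are at most $2^q$ blocks.

\begin{claim}\label{cl:blocks}
The vertices outside the blocks have measure $\Os(\eps)$, and $\sum_Bs_B=2^{q-1}$. Any two blocks lie on opposite sides of some piece.
\end{claim}

\begin{proof}
Let $\sigma_X$ be the measure of the stray pairs in $X\times X$. By \eqref{eq:low}, $\mu(X)^2\le s(X)\theta\mu(X)+\sigma_X$. Summing over $X$ gives
\begin{equation}\label{eq:positive}
\sum_X\mu(X)\max\{r_X-1,0\}=\Os(\eps).
\end{equation}
Nested vertices with the same value of $s$ have the same type. So Claim~\ref{cl:weights} gives
\[
\sum_{s(X)=1}\mu(X)(1-r_X)\le\Os(\eps).
\]
Together with \eqref{eq:positive}, this shows that each block with $s_B=1$ has measure $\rho+\Os(\eps)$, and that the other vertices with $s(x)=1$ have measure $\Os(\eps)$.

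Consider a block with $I(B)=\{i\}$, and let $Z$ be the set of vertices with $s(x)=2$ which are nested with those of $B$. By \eqref{eq:low},
\[
\mu(B)^2+2\mu(B)\mu(Z)-\Os(\eps)\le e_i(B\cup Z)\le\theta\big(\mu(B)+\mu(Z)\big).
\]
As $\mu(B)=\rho+\Os(\eps)$, we get $\mu(Z)=\Os(\eps)$. Combining this with Claim~\ref{cl:weights} and \eqref{eq:low}, we see that outside a set of measure $\Os(\eps)$, every pair with $K\ne0$ lies within a single type with $s\in\{1,2\}$. Since $K$ is constant on the product of two blocks, which has measure at least $\rho^2/4$, it must vanish there. This proves the last assertion.

On $X\times X$ we have $K=2^{q-s(X)}=1/(s(X)\rho)$. So \eqref{eq:psd} now gives $\sum_X\mu(X)r_X\ge1-\Os(\eps)$. With \eqref{eq:positive}, this yields $\sum_X\mu(X)|r_X-1|=\Os(\eps)$. Thus the vertices outside the blocks have measure $\Os(\eps)$, and each block has measure $s_B\rho+\Os(\eps)$. Hence $\sum_Bs_B=2^{q-1}+\Os(\eps)$, and the error term vanishes by integrality.
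\end{proof}

The next claim proves (a). It is important that it holds for every choice of sides.

\begin{claim}\label{cl:cover}
The blocks satisfy (a). Moreover, if one side of every piece is chosen arbitrarily, then some block lies in the chosen side of every piece containing it.
\end{claim}

\begin{proof}
Associate to $B$ the following subcube of $\{0,1\}^q$. The coordinates in $I(B)$ are free. For $i\notin I(B)$, coordinate $i$ is $0$ if $B$ lies in the chosen side of its piece of color $i$, and $1$ otherwise. By Claim~\ref{cl:blocks}, these subcubes are disjoint, and their sizes sum to $\sum_B2s_B=2^q$. So they form a tiling. The block whose subcube contains the origin has the required property.
\end{proof}

It remains to place the vertices outside the blocks. Let $P$ be a piece of color $i$. We say that a vertex $y$ is \emph{anchored} to a side of $P$ if it has at least $\delta N$ neighbors of color $i$ in the \emph{opposite} side. It is \emph{detached} from $P$ if it is anchored to neither side. A side of $P$ is \emph{admissible} for $y$ if $y$ is anchored to it or detached from $P$. Let $S_B$ be the set of vertices for which every side containing $B$ is admissible.

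\begin{claim}\label{cl:fit}
The sets $S_B$ cover $V$. If $y\in S_B$ is detached from a piece containing $B$, then $y\in M$.
\end{claim}

\begin{proof}
Every piece has a side which is admissible for a given vertex $y$. Choosing such sides and applying Claim~\ref{cl:cover}, we find a block $B'$ with $y\in S_{B'}$. If $y$ is detached from a piece containing $B$, we may choose the side of that piece which does not contain $B$. Then $B'\ne B$.
\end{proof}

By Lemma~\ref{lem:pieces}(c), each vertex is anchored to every side containing it, so $B\subseteq S_B$. Suppose that $x\in B$ also lies in $S_{B'}$ for some $B'\ne B$, and take a piece with $B$ and $B'$ on opposite sides. As $x$ is not detached from this piece, it is anchored to the side containing $B'$. So $x$ has at least $\delta N$ neighbors in its own side, in the color of the piece, and these edges are costly. Such vertices $x$ have measure at most $\pi/\delta\le\eps$. Together with Claims~\ref{cl:blocks} and~\ref{cl:fit}, this proves (c).

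Finally, let $yy'$ be a non-costly edge in $S_B$ with color $i\notin I(B)$, and let $P$ be the piece of color $i$ containing $B$. The vertices $y$ and $y'$ are not both anchored to the side containing $B$, since then $yy'$ would be costly. So one of them is detached from $P$, and lies in $M$ by Claim~\ref{cl:fit}. If $y$ is detached from $P$, then there are fewer than $\delta N$ choices of $y'$ in $B$, and any other choice lies in $Y$. If $y$ is not detached, then $y'\in M\subseteq Y$. Summing over $i$, we see that $y$ lies in at most $q(\delta+\mu(Y))N=\Os(\eps)N$ such edges. This proves (d).
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
In both proofs, the bound in one direction is \eqref{eq:construction}. We keep the notation of Section~\ref{sec:structure}.

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Let $N=2^{q-1}(\ell-1)+1$, and suppose that some $q$-coloring of $E(K_N)$ has no monochromatic $C_\ell$. We have $\theta N\ge(1+\eps)(\ell-1)$, and $\ell\ge\delta^{-20}\log N$ by \eqref{eq:params}. So by Lemma~\ref{lem:cycle} there are no costly edges, and Proposition~\ref{prop:structure} applies.

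The sets $S_B$ cover $V$ and $\sum_Bs_B=2^{q-1}$, so some block has $|S_B|\ge s_B(\ell-1)+1$. By parts (b) and (d) of the proposition, the edges in $S_B$ with colors in $I(B)$ form a graph of minimum degree at least
\[
|S_B|-1-\Os(\eps)N>\tfrac34|S_B|.
\]
If $s_B=1$, this graph contains $C_\ell$ by Lemma~\ref{lem:known}(b). If $s_B=2$, then $|S_B|\ge2\ell-1\ge n_0$, and it contains a monochromatic $C_\ell$ by Lemma~\ref{lem:known}(c). Either way we have a contradiction.
\end{proof}

For the counting result, costly edges may be present, and the wrongly colored edges in the sets $S_B$ cause a loss. Each loss has a matching gain. A costly edge lies in very many cycles, and a vertex of $M$ is counted in two of the sets $S_B$.

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Fix $q$ and $\ell$, let $N$ be large, and consider a $q$-coloring of $E(K_N)$. Let $\tau=\sum_it(W_i)$ be the measure of the monochromatic closed walks of length $\ell$. The number of monochromatic labeled copies of $C_\ell$ is $(\tau+o(1))N^\ell$, so our goal is to prove that $\tau\ge\rho^{\ell-1}-o(1)$. We may assume that $\tau\le2\rho^{\ell-1}$.

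By Lemma~\ref{lem:walks}, $\tau\ge\pi\Lambda\rho^{\ell-1}$. Hence $\pi\le2/\Lambda\le\eps\delta$, and Proposition~\ref{prop:structure} applies. Let $\eta=\mu(M)$ and $m_B=\mu(S_B)$. Then $\sum_Bm_B\ge1+\eta$ and $\eta\le\mu(Y)\le\rho/2$. Call a monochromatic closed walk \emph{inner} if, for some $B$, it lies in $S_B$ and has a color in $I(B)$.

We first count the inner walks. By Proposition~\ref{prop:structure}(d), the pairs in $S_B\times S_B$ which are not edges with a color in $I(B)$ have measure at most
\[
\beta=\pi+\Os(\eps\eta)+1/N.
\]
This is at most $m_B^2/1000$, as $m_B\ge\rho/2$. By Lemma~\ref{lem:robust} and convexity, using $\sum_Bs_B=1/\rho$,
\begin{equation}\label{eq:inner}
\sum_B\sum_{i\in I(B)}t(W_i[S_B])\ge e^{-\Os(\ell\beta)}\sum_Bs_B\Big(\frac{m_B}{s_B}\Big)^\ell\ge e^{-\Os(\ell\beta)}\rho^{\ell-1}(1+\eta)^\ell.
\end{equation}
A walk is counted more than once here only if all its vertices lie in $M$. The overcount is therefore at most $2^q\eta^\ell\le\eta\rho^{\ell-1}$. Since $1+\eta\ge e^{\eta/2}$ and $e^x\ge1+x$, the inner walks have measure at least
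\[
\rho^{\ell-1}\big(1+\ell\eta/2-\Os(\ell\beta)-\eta\big).
\]

Next we count the walks which are not inner. Let $yy'$ be a costly edge of color $i$, and consider the walks $(y,y',x_3,\dots,x_\ell)$ given by Lemma~\ref{lem:walks}. Their last $\ell-2$ vertices lie in a piece of color $i$. If such a walk is inner, then it lies in some $S_B$ with $i\in I(B)$. The block $B$ misses the piece by Proposition~\ref{prop:structure}(b), so $x_3,\dots,x_\ell\in Y$. These choices have measure at most $(\rho/2)^{\ell-2}\le\rho^{\ell-1}$. Thus the walks which are not inner have measure at least $(\Lambda-1)\pi\rho^{\ell-1}$.

Adding the two estimates, and using \eqref{eq:params} and the choice of $\eps$, we conclude that
\begin{align*}
\frac{\tau}{\rho^{\ell-1}}&\ge1+\Big(\frac\ell2-1-\Os(\eps\ell)\Big)\eta+\big(\Lambda-1-\Os(\ell)\big)\pi-\Os(\ell/N)\\
&\ge1+\eta+\pi-\Os(\ell/N).
\end{align*}
Letting $N\to\infty$ proves that $c_q(C_\ell)=\rho^{\ell-1}$.

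If $\tau=\rho^{\ell-1}+o(1)$, then the same inequality forces $\eta$ and $\pi$, and hence $\beta$, to be $o(1)$. By \eqref{eq:inner} and strict convexity, $m_B=s_B\rho+o(1)$ for every block. Keeping each vertex of $M$ in just one of its sets $S_B$ gives the required partition.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
\subsection{On the length of the cycle}\label{sec:threshold}
Let $f(q)$ be the least integer such that every $q$-coloring of $E(K_{2^q+1})$ has a monochromatic odd cycle of length at most $f(q)$. Erd\H os and Graham \cite{EGr} asked how fast $f(q)$ grows. If $\ell<f(q)$ is odd, then some such coloring has no monochromatic closed walk of length $\ell$. Replacing each vertex by a clique in a new color, as in \cite{DJ}, gives
\[
r_{q+1}(C_\ell)>(2^q+1)(\ell-1)\qquad\text{and}\qquad c_{q+1}(C_\ell)\le(2^q+1)^{1-\ell}.
\]
So both of our formulas fail for $q+1$ colors and this $\ell$.

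Day and Johnson \cite{DJ} proved that $f(q)\ge2^{\Omega(\sqrt{\log q})}$. The threshold in each of our theorems therefore lies between $2^{\Omega(\sqrt{\log q})}$ and $2^{O(q)}$. The best upper bound we know is $f(q)=O(q^{3/2}2^{q/2})$, due to Janzer and Yip \cite{JY}, who improved a result of Gir\~ao and Hunter \cite{GH}. A subexponential threshold in either theorem would thus give a subexponential bound on $f(q)$. It is natural to ask whether the thresholds are at most polynomial in $q$ and $f(q)$.

\subsection{Other open problems}
We have not tried to optimize $C$, and our proof says nothing about short cycles in three colors. Is $c_3(C_\ell)=4^{1-\ell}$ for every odd $\ell\ge5$?

Theorem~\ref{thm:mult} is an asymptotic statement, and it does not distinguish between tiles of dimensions one and two. It would be interesting to find the exact minimum number of monochromatic copies of $C_\ell$ for large $N$. We expect the lower-order terms to favor tilings by one-dimensional tiles, that is, perfect matchings of the cube.

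\begin{thebibliography}{99}
\small
\bibitem{BLSSW} F.~S. Benevides, T.~\L uczak, A.~Scott, J.~Skokan, and M.~White, Monochromatic cycles in 2-coloured graphs, \emph{Combin. Probab. Comput.} \textbf{21} (2012), 57--87.
\bibitem{Bo} J.~A. Bondy, Pancyclic graphs I, \emph{J. Combin. Theory Ser. B} \textbf{11} (1971), 80--84.
\bibitem{BE} J.~A. Bondy and P.~Erd\H os, Ramsey numbers for cycles in graphs, \emph{J. Combin. Theory Ser. B} \textbf{14} (1973), 46--54.
\bibitem{CKPSTY} J.~Cummings, D.~Kr\'al', F.~Pfender, K.~Sperfeld, A.~Treglown, and M.~Young, Monochromatic triangles in three-coloured graphs, \emph{J. Combin. Theory Ser. B} \textbf{103} (2013), 489--503.
\bibitem{DJ} A.~N. Day and J.~R. Johnson, Multicolour Ramsey numbers of odd cycles, \emph{J. Combin. Theory Ser. B} \textbf{124} (2017), 56--63.
\bibitem{EGa} P.~Erd\H os and T.~Gallai, On maximal paths and circuits of graphs, \emph{Acta Math. Acad. Sci. Hungar.} \textbf{10} (1959), 337--356.
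\bibitem{EGr} P.~Erd\H os and R.~L. Graham, On partition theorems for finite graphs, in \emph{Infinite and finite sets}, North-Holland, 1975, 515--527.
\bibitem{FS} R.~J. Faudree and R.~H. Schelp, All Ramsey numbers for cycles in graphs, \emph{Discrete Math.} \textbf{8} (1974), 313--329.
\bibitem{FW} J.~Fox and Y.~Wigderson, Ramsey multiplicity and the Tur\'an coloring, \emph{Adv. Comb.} (2023), Paper No. 2.
\bibitem{GH} A.~Gir\~ao and Z.~Hunter, Monochromatic odd cycles in edge-coloured complete graphs, preprint, 2024.
\bibitem{JST} C.~Jagger, P.~\v S\v tov\'\i\v cek, and A.~Thomason, Multiplicities of subgraphs, \emph{Combinatorica} \textbf{16} (1996), 123--141.
\bibitem{JY} O.~Janzer and F.~Yip, Short monochromatic odd cycles, preprint, 2025.
\bibitem{JS} M.~Jenssen and J.~Skokan, Exact Ramsey numbers of odd cycles via nonlinear optimisation, \emph{Adv. Math.} \textbf{376} (2021), 107444.
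\bibitem{KPS} A.~Kiem, S.~Pokutta, and C.~Spiegel, The four-color Ramsey multiplicity of triangles, arXiv:2312.08049.
\bibitem{KSS} Y.~Kohayakawa, M.~Simonovits, and J.~Skokan, The 3-colored Ramsey number of odd cycles, \emph{Electron. Notes Discrete Math.} \textbf{19} (2005), 397--402.
\bibitem{KLOS} D.~K\"uhn, A.~Lo, D.~Osthus, and K.~Staden, The robust component structure of dense regular graphs and applications, \emph{Proc. Lond. Math. Soc.} \textbf{110} (2015), 19--56.
\bibitem{Lu} T.~\L uczak, $R(C_n,C_n,C_n)\le(4+o(1))n$, \emph{J. Combin. Theory Ser. B} \textbf{75} (1999), 174--187.
\bibitem{LSS} T.~\L uczak, M.~Simonovits, and J.~Skokan, On the multi-colored Ramsey numbers of cycles, \emph{J. Graph Theory} \textbf{69} (2012), 169--175.
\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} \textbf{15} (2006), 229--251.
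\bibitem{Ro} V.~Rosta, On a Ramsey-type problem of J.~A. Bondy and P.~Erd\H os I, II, \emph{J. Combin. Theory Ser. B} \textbf{15} (1973), 94--120.
\bibitem{Si} A.~F. Sidorenko, Cycles in graphs and functional inequalities, \emph{Math. Notes} \textbf{46} (1989), 877--882.
\bibitem{SJ} A.~Sinclair and M.~Jerrum, Approximate counting, uniform generation and rapidly mixing Markov chains, \emph{Inform. and Comput.} \textbf{82} (1989), 93--133.
\end{thebibliography}
\end{document}
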